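# LATTICES IN THE HODGE REALIZATION OF SMOOTH PROJECTIVE VARIETIES

Claude

*Autonomous unpublished manuscript*

*ABSTRACT. Over a subfield of the complex numbers, we show that every Galois-stable lattice in the realization of a smooth projective variety is a direct summand of the integral cohomology, modulo torsion and in the same degree, of another smooth projective variety. We also prove a counterpart for homotopy types: whether a simply connected finite complex is a retract of a smooth projective variety depends only on its rational homotopy type.*

## Introduction

The Hodge realization of Voevodsky's motives was constructed with rational coefficients by Huber [H00] and with integral coefficients by Lecomte and Wach [LW]. The second functor remembers a lattice, and one would like to know what geometry imposes on this lattice. Among mixed motives one can change it by forming the cone of a map to a torsion motive, but such a cone need not be pure. For smooth projective varieties, isogenies of abelian varieties produce all the lattices in weight one. In higher weight there is no general geometric notion of isogeny. We show that all lattices occur nevertheless.

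Let $k$ be a subfield of $\mathbf C$ and $X$ a smooth projective variety over $k$. The space $H^n(X,\mathbf Q)$ carries a Hodge structure, a de Rham $k$-structure and, adelically, a Galois action. A subspace compatible with these three structures is called a *subsystem*. A lattice is *stable* if the Galois group preserves its profinite completion (see 2.1).

**THEOREM 0.1.** *Let $n\ge2$ and let $\Lambda$ be a stable lattice in a subsystem of $H^n(X,\mathbf Q)$. There is a smooth, projective, geometrically connected variety $Y$ over $k$, of dimension $n+1$, such that $\Lambda$ is a direct summand of $H^n(Y,\mathbf Z)/\mathrm{torsion}$, compatibly with the three structures.*

For $k=\mathbf C$, this says that a torsion-free integral Hodge structure is a direct summand of some $H^n(Y,\mathbf Z)$ as soon as it is one rationally. No Tate twist is needed. The $\ell$-adic form is the following.

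**COROLLARY 0.2.** *For $n\geq 2$, every Galois-stable $\mathbf Z_\ell$-lattice in a direct summand of the representation $H^n_{\text{ét}}(X_{\bar k},\mathbf Q_\ell)$ is a direct summand of $H^n_{\text{ét}}(Y_{\bar k},\mathbf Z_\ell)/\mathrm{torsion}$, for some $Y$ as above.*

Our second theorem concerns the whole homotopy type. Here $k=\mathbf C$.

**THEOREM 0.3.** *Let $F\to X(\mathbf C)$ be a fibration whose fibres are connected and have finite abelian homotopy groups. Let $K$ be a connected finite complex of dimension at most $d$, where $d\ge1$, and let $f:K\to F$ be continuous. There are a connected smooth projective variety $Y$ of dimension $d$ and continuous maps*
$$K\xrightarrow{\ g\ }Y(\mathbf C)\xrightarrow{\ s\ }F$$
*such that $sg$ is homotopic to $f$ and $s$ lifts an algebraic morphism $Y\to X$.*

**COROLLARY 0.4.** *For a simply connected finite complex, being a homotopy retract of a smooth projective variety depends only on the rational homotopy type. The suspension of any connected finite complex is such a retract. So are all simply connected finite complexes with finite reduced homology, and all simply connected compact Lie groups.*

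**COROLLARY 0.5.** *Let $X$ be connected, $n\ge2$, and let $A$ be any subspace of $H^n(X,\mathbf Z/\ell)$, with $\ell$ prime. There is a morphism $Y\to X$, with $Y$ connected, smooth and projective, which is injective on mod $\ell$ cohomology in degrees below $n$ and has kernel exactly $A$ in degree $n$.*

These results reduce integral questions to rational ones. They do not settle the rational questions: we prove nothing about the Hodge conjecture, about conservativity, or about which rational Hodge structures are geometric. Nor do we show that the projector in Theorem 0.1 comes from an integral algebraic cycle.

Section 1 explains how to pass from an open variety with a finite gerbe to a projective variety, by the method of Godeaux and Serre [Se58]. In Section 2 we build gerbes which change a lattice by a prescribed amount, using a finite version of the idea of Kan and Thurston [KT76]. Section 3 treats homotopy types. We end with a comparison with earlier constructions.

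CONVENTIONS. Varieties are quasi-projective over $k$, and $\bar k$ is the algebraic closure of $k$ in $\mathbf C$. In topological statements, a variety stands for its space of complex points, and a Deligne–Mumford stack for the classifying space of the associated orbifold. We write
$$H^n(T)_{\mathbf Z}=\mathrm{Im}\big(H^n(T,\mathbf Z)\to H^n(T,\mathbf Q)\big)=\mathrm{Ker}\big(H^n(T,\mathbf Q)\to H^n(T,\mathbf Q/\mathbf Z)\big).$$

## 1. Gerbes and projective varieties

### 1.1. Reminders on good groups

A group $\Gamma$ is *good* [Se94, I.2.6] if the map
$$\varinjlim H^*(\Gamma/\Gamma',A)\longrightarrow H^*(\Gamma,A)$$
is bijective for every finite $\Gamma$-module $A$. Here $\Gamma'$ runs over the normal subgroups of finite index acting trivially on $A$. If $B\Gamma$ has finite skeleta, the same then holds for $A=\mathbf Q/\mathbf Z$.

Iterated extensions of finitely generated free groups are good (loc. cit.). Goodness is invariant under commensurability, and a free product of two finitely generated, residually finite, good groups is good [GJZ08].

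A *closed oriented pseudomanifold* of dimension $n$ is a finite simplicial complex which is the union of its $n$-simplices, in which each $(n-1)$-simplex lies in exactly two of them, and whose $n$-simplices are coherently oriented. We use the following known result.

**THEOREM 1.1.1.** *For every closed oriented pseudomanifold $P$ there is a finite complex $P'$ with a map $P'\to P$, surjective on integral homology, such that each component of $P'$ is aspherical with residually finite, good fundamental group.*

One takes for $P'$ the strict hyperbolization of Charney and Davis; asphericity and surjectivity on homology are in [DJ91] and [CD95]. Its fundamental group is virtually compact special by Lafont and Ruffoni [LR24], who use Agol's theorem. Such groups are residually finite, and they are good [Sch14].

### 1.2. Root stacks

Let $\bar U$ be smooth, projective and geometrically connected, and let $U$ be the complement of a strict normal crossings divisor. Fix a surjection $H\to G$ of finite groups and a $G$-torsor on $U$.

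For $N$ divisible by $|G|$, let $\bar U_N$ be the stack obtained by taking $N$-th roots of all the boundary components. The torsor extends to $\bar U_N$ by Abhyankar's lemma. Put
$$\mathcal G=U\times_{BG}BH,\qquad \mathcal Y_N=\bar U_N\times_{BG}BH .$$
The $\mathcal Y_N$ are smooth, proper, geometrically connected Deligne–Mumford stacks over $k$, with coarse space $\bar U$. They form an inverse system, and each contains $\mathcal G$ as an open substack. For $H=1$, part (ii) below is known; see [CSST17].

**PROPOSITION 1.2.1.** *(i) The map $H^*(\bar U,\mathbf Q)\to H^*(\mathcal Y_N,\mathbf Q)$ is bijective.*

*(ii) Let $\mathcal A$ be $\mathbf Q/\mathbf Z$, or a local system of finite abelian groups on some $\mathcal Y_{N_0}$. Then $\varinjlim_N H^*(\mathcal Y_N,\mathcal A)\to H^*(\mathcal G,\mathcal A)$ is bijective.*

PROOF: Take a small polydisc in $\bar U(\mathbf C)$, centred at a point where $r$ branches of the boundary meet. Over it, $\mathcal G$ has the homotopy type of $B\Theta$, where $\Theta=\mathbf Z^r\times_GH$, and $\mathcal Y_N$ has that of $B(\Theta/N\mathbf Z^r)$. The group $\Theta/N\mathbf Z^r$ is finite, so (i) follows from the Leray spectral sequence.

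The group $\Theta$ is commensurable with $\mathbf Z^r$, hence good, and the $N\mathbf Z^r$ are cofinal among its subgroups of finite index. The higher direct images of $\mathcal A$ along $\mathcal Y_N\to\bar U$ therefore have as colimit its higher direct images along $\mathcal G\to\bar U$. Cohomology of the compact space $\bar U(\mathbf C)$ commutes with filtered colimits of sheaves, so the Leray spectral sequences give (ii). □

### 1.3. The Godeaux–Serre construction

**PROPOSITION 1.3.1.** *Let $\mathcal Y=\mathcal Y_N$ and $d\ge1$. There are a smooth, projective, geometrically connected variety $Y$ of dimension $d$, a morphism $v:Y\to\mathcal Y$, and a line bundle on $Y$ with Chern class $\xi$, all defined over $k$, such that:*

*(i) for $n<d$, the map $(a_i)\mapsto\sum\xi^i\,v^*a_i$ is an isomorphism $\bigoplus_{i\ge0}H^{n-2i}(\mathcal Y,\mathbf Z)\to H^n(Y,\mathbf Z)$;*

*(ii) every map to $\mathcal Y$ from a complex of dimension at most $d$ factors through $v$ up to homotopy.*

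PROOF: Let $E$ be the direct sum of the tautological root line bundles and the bundle given by the regular representation of $H$. The stabilizers of $\mathcal Y$ act faithfully on the fibres of $E$. Fix $a>d$ and let $\mathcal P\to\mathcal Y$ be the projective bundle of $(E\oplus\mathcal O)^{\oplus a}$. It has a section.

A nontrivial element of a stabilizer does not act as a scalar on the fibre of $E\oplus\mathcal O$. Each of its eigenspaces in the fibre of $(E\oplus\mathcal O)^{\oplus a}$ thus has codimension at least $a$. So the closed locus $\Sigma\subset\mathcal P$ of points with nontrivial stabilizer has codimension at least $a$.

The coarse space $\bar P$ of $\mathcal P$ is projective. Indeed, a power of $\mathcal O(1)$ descends to $\bar P$ and is ample on the fibres of $\bar P\to\bar U$. The smooth variety $P^\circ=\mathcal P-\Sigma$ is open in $\bar P$.

Let $Y$ be a general linear section of $\bar P$ of dimension $d$. It can be chosen over the infinite field $k$. It lies in $P^\circ$ because $d<a$, and it is smooth by Bertini's theorem.

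By the Lefschetz theorem for general linear sections of a smooth quasi-projective variety [GM88, II.1.2], the map $Y\to P^\circ$ is $d$-connected. By general position, $P^\circ\to\mathcal P$ is $(2a-1)$-connected. Hence $Y\to\mathcal P$ is $d$-connected. Now (i) follows from the projective bundle formula, and (ii) from the existence of a section. □

## 2. Lattices

### 2.1. Systems of realizations

A *system* of weight $n$ is a rational Hodge structure $V$ of weight $n$ together with:

- a $k$-form of $V\otimes\mathbf C$ on which the Hodge filtration is defined;
- a continuous linear action of $\mathrm{Gal}(\bar k/k)$ on $V\otimes\mathbf A_f$.

A lattice $\Lambda\subset V$ is *stable* if $\Lambda\otimes\hat{\mathbf Z}$ is Galois-stable. It is a *direct summand* of a lattice $\Lambda'\subset V'$ if there are morphisms of systems $V\to V'\to V$ which respect the lattices and compose to the identity. Note that $\Lambda$ and $\frac1m\Lambda$ are isomorphic.

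For $X$ smooth and projective, $H^n(X,\mathbf Q)$ is a semisimple system. Indeed, an ample class defined over $k$ gives, through the Lefschetz decomposition, a polarization which is a morphism of systems. The orthogonal of a subsystem is then a complementary subsystem.

For $U$ smooth, we denote by $W^n(U)\subset H^n(U,\mathbf Q)$ the part of weight $n$. It is the image of the cohomology of any smooth compactification, so it is a semisimple system too.

### 2.2. Aspherical varieties

Call a smooth variety $U$ *elementary* if each component of $U(\mathbf C)$ is aspherical, with fundamental group an iterated extension of finitely generated free groups. Elliptic curves are elementary. So are products and disjoint unions of elementary varieties. The next lemma is Artin's [SGA4, XI]; we recall the argument over $k$.

**LEMMA 2.2.1.** *Every smooth variety has a dense open subset which is elementary.*

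PROOF: We may assume the variety irreducible, of dimension $e>0$. Choose a subfield of its function field which contains $k$, has transcendence degree $e-1$, and is algebraically closed in the function field. After shrinking, we get a morphism $U\to B$ of smooth varieties whose generic fibre is a smooth, geometrically connected, affine curve.

Shrinking $B$, we may assume that $U$ is the complement of a nonempty finite étale divisor in a smooth projective relative curve. Then $U(\mathbf C)\to B(\mathbf C)$ is a fibre bundle whose fibres are punctured surfaces. By induction we may shrink $B$ further to make it elementary. The homotopy exact sequence concludes. □

**PROPOSITION 2.2.2.** *Let $X$ be smooth and projective, and $n\ge1$. Then $H^n(X,\mathbf Q)$ is isomorphic to a subsystem of $W^n(U)$ for some elementary, geometrically connected $U$.*

PROOF: We first drop the connectedness requirement and argue by induction on $n\ge0$. Let $U_0\subset X$ be dense, open and elementary. By [D74, 8.2.8], the kernel of $H^n(X,\mathbf Q)\to W^n(U_0)$ is a quotient of
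$$\bigoplus_Z H^{n-2c}(\tilde Z,\mathbf Q)(-c).$$
Here $Z$ runs over the components of $X-U_0$, the integer $c\ge1$ is the codimension of $Z$, and $\tilde Z$ is a projective resolution of $Z$.

By induction, $H^{n-2c}(\tilde Z,\mathbf Q)$ embeds in $W^{n-2c}(U_Z)$ with $U_Z$ elementary. Its twist by $-c$ then embeds in $W^n(U_Z\times E^c)$, for an elliptic curve $E$ over $k$. By semisimplicity, $H^n(X,\mathbf Q)$ embeds in $W^n(U')$, where $U'$ is the disjoint union of $U_0$ and the $U_Z\times E^c$.

Let $U_i$ be the connected components of $U'$, with fields of constants $k_i$. Let $U$ be the product of the Weil restrictions $R_{k_i/k}U_i$. Over $\bar k$ it is the product of all the components of $U'_{\bar k}$, so it is elementary and geometrically connected. Since $n\ge1$, pullback along the projections embeds the system $W^n(U')$ in $W^n(U)$. □

### 2.3. Gerbes with prescribed kernel

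Let $U$ be elementary and geometrically connected, and put $\pi=\pi_1(U(\mathbf C))$. The profinite completion $\hat\pi$ is the kernel of $\pi_1^{\text{ét}}(U)\to\mathrm{Gal}(\bar k/k)$. Since $\pi$ is good and $U(\mathbf C)$ is aspherical,
$$H^n(U,\mathbf Q/\mathbf Z)=H^n(\pi,\mathbf Q/\mathbf Z)=H^n(\hat\pi,\mathbf Q/\mathbf Z).$$
The Galois action on this group is induced by conjugation in $\pi_1^{\text{ét}}(U)$.

**PROPOSITION 2.3.1.** *Let $n\ge2$ and let $A\subset H^n(U,\mathbf Q/\mathbf Z)$ be a finite Galois-stable subgroup. There are a finite quotient $G$ of $\pi_1^{\text{ét}}(U)$ and a surjection $H\to G$ of finite groups such that, for $\mathcal G=U\times_{BG}BH$,*
$$\mathrm{Ker}\big(H^n(U,\mathbf Q/\mathbf Z)\to H^n(\mathcal G,\mathbf Q/\mathbf Z)\big)=A.$$

PROOF: We first find an infinite group with the right kernel, and then pass to a finite quotient of it.

We have $H^n(U,\mathbf Q/\mathbf Z)=\mathrm{Hom}(H_n(U,\mathbf Z),\mathbf Q/\mathbf Z)$. Let $B\subset H_n(U,\mathbf Z)$ be the annihilator of $A$. As $A$ is finite, it is in turn the annihilator of $B$.

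Represent finitely many generators of $B$ by maps $P_j\to U(\mathbf C)$ from closed oriented pseudomanifolds. Since $U(\mathbf C)$ is connected and $n\geq 2$, connected sums allow us to assume that any two $n$-simplices of $P_j$ are joined by a chain of adjacent ones. Then $H_n(P_j,\mathbf Z)=\mathbf Z$.

Let $P'_j\to P_j$ be as in Theorem 1.1.1, and let $\Delta$ be the free product of the fundamental groups of all the components of all the $P'_j$. We obtain a homomorphism $\Delta\to\pi$ whose image on $H_n$ is exactly $B$. Hence
$$\mathrm{Ker}\big(H^n(\pi,\mathbf Q/\mathbf Z)\to H^n(\Delta,\mathbf Q/\mathbf Z)\big)=A.\tag{2.3.2}$$

Choose a finite quotient $G$ of $\pi_1^{\text{ét}}(U)$ so large that all elements of $A$ come from the image $G_0$ of $\pi$ in $G$. Let $\tilde A\subset H^n(G_0,\mathbf Q/\mathbf Z)$ be the inverse image of $A$. This is a finite group. It is stable under conjugation by $G$, because $A$ is Galois-stable.

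Extend $\Delta\to\pi\to G_0$ to a surjection
$$\varphi:\Gamma=\Delta*\Phi\longrightarrow G,$$
where $\Phi$ is a finitely generated free group. Put $\Gamma_0=\varphi^{-1}(G_0)$. It is normal of finite index in $\Gamma$ and contains $\Delta$.

Thus $B\Gamma_0$ is a finite graph with a copy of $B\Delta$ attached at each vertex, these copies corresponding to conjugates of $\Delta$. As $n\ge2$, a class in $H^n(\Gamma_0,\mathbf Q/\mathbf Z)$ vanishes if it vanishes on all these conjugates. By (2.3.2) and the stability of $\tilde A$ under conjugation, $\tilde A$ vanishes on $\Gamma_0$.

The group $\Gamma_0$ is good by 1.1. So $\tilde A$ already vanishes on $\Gamma_0/\Gamma_1$, for some normal subgroup $\Gamma_1\subset\mathrm{Ker}\,\varphi$ of finite index in $\Gamma_0$. Shrinking $\Gamma_1$, we may assume it normal in $\Gamma$. Set $H=\Gamma/\Gamma_1$ and $H_0=\Gamma_0/\Gamma_1$.

The gerbe $\mathcal G$ is a classifying space for $\Pi=\pi\times_{G_0}H_0$. The subgroup $A$ vanishes on $\Pi$, since $\tilde A$ vanishes on $H_0$. Conversely, $\Delta\to\pi$ factors through $\Pi$, so by (2.3.2) a class which vanishes on $\Pi$ belongs to $A$. □

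### 2.4. Proof of Theorem 0.1

By Proposition 2.2.2, we may assume that $V=\Lambda\otimes\mathbf Q$ is a subsystem of $W=W^n(U)$, with $U$ elementary and geometrically connected. Write $W=V\oplus V'$ and choose a stable lattice $\Lambda'\subset V'$. After dividing $\Lambda$ and $\Lambda'$ by an integer, $\Lambda\oplus\Lambda'$ contains $W\cap H^n(U)_{\mathbf Z}$. Put
$$L=H^n(U)_{\mathbf Z}+\Lambda+\Lambda',\qquad A=L/H^n(U)_{\mathbf Z}\subset H^n(U,\mathbf Q/\mathbf Z).$$
Then $L\cap W=\Lambda\oplus\Lambda'$, and $A$ is finite and Galois-stable.

Take $H\to G$ as in Proposition 2.3.1. Choose a smooth projective compactification $\bar U$ with strict normal crossings boundary, and form the stacks $\mathcal Y_N$. Let $T=H^n(\bar U,\mathbf Q)$ and let $r:T\to W$ be the restriction. By 1.2.1(i), the groups $L_N=H^n(\mathcal Y_N)_{\mathbf Z}$ form an increasing family of lattices in $T$.

An element $x\in T$ lies in some $L_N$ if and only if it maps to zero in
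$$\varinjlim H^n(\mathcal Y_N,\mathbf Q/\mathbf Z)=H^n(\mathcal G,\mathbf Q/\mathbf Z).$$
By the choice of $\mathcal G$, this means that $r(x)\in L$. Therefore
$$\bigcup_N L_N=r^{-1}(\Lambda\oplus\Lambda').\tag{2.4.1}$$

Choose a morphism of systems $\sigma:W\to T$ with $r\sigma=\mathrm{id}$. Since $\Lambda$ is finitely generated, (2.4.1) gives $\sigma(\Lambda)\subset L_N$ for some $N$. It also shows that $r$, followed by the projection to $V$, maps $L_N$ into $\Lambda$. So $\Lambda$ is a direct summand of $L_N$.

Finally apply Proposition 1.3.1 to $\mathcal Y_N$ with $d=n+1$. The decomposition
$$H^n(Y,\mathbf Q)\simeq\bigoplus_i H^{n-2i}(\bar U,\mathbf Q)(-i)$$
is one of systems, as it is induced by a morphism $Y\to\bar U$ and a line bundle defined over $k$. By 1.3.1(i) it also decomposes the lattice $H^n(Y)_{\mathbf Z}$, and the term $i=0$ is $L_N$. □

PROOF of Corollary 0.2: Complete the given lattice to a stable lattice $M$ in $H^n_{\text{ét}}(X_{\bar k},\mathbf Q_\ell)$ by adding one in a complementary representation. There is a lattice $\Lambda\subset H^n(X,\mathbf Q)$ whose completion is $M$ at $\ell$ and agrees with that of $H^n(X)_{\mathbf Z}$ at the other primes. It is stable, and Theorem 0.1 applies. □

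## 3. Homotopy types

In this section $k=\mathbf C$. Let $K$ be a CW complex, and let $(T_i)$ be a cofiltered system of spaces of CW type with compatible maps $g_i:K\to T_i$. We say that $(T_i)$ *approximates* $K$ if, for every $i$ and every local system $\mathcal A$ of finite abelian groups on $T_i$, the map
$$\varinjlim_jH^*(T_j,\mathcal A)\longrightarrow H^*(K,\mathcal A)$$
is bijective.

For example, by 1.2.1(ii) with $H=1$, the tower of root stacks $\bar U_{N!}$ approximates $U$. Here we replace the tower by one of fibrations, so that the maps from $U$ can be made strictly compatible.

### 3.1. Approximation by smooth affine varieties

Let $K$ be a finite complex and $C(K)$ its ring of continuous complex functions. The $\mathbf C$-points of an étale $C(K)$-algebra form a space locally homeomorphic to $K$. This defines a morphism of topoi $\varepsilon:K\to(\mathrm{Spec}\,C(K))_{\text{ét}}$. The following lemma is well known.

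**LEMMA 3.1.1.** *For every abelian étale sheaf $\mathcal F$, the map $H^*_{\text{ét}}(\mathrm{Spec}\,C(K),\mathcal F)\to H^*(K,\varepsilon^*\mathcal F)$ is bijective.*

PROOF: Each prime of $C(K)$ lies in a unique maximal ideal. This gives a map $\rho:\mathrm{Spec}\,C(K)\to K$. The inverse image of an open set $O$ is the union of the $D(f)$ with $\mathrm{supp}\,f\subset O$. So $\rho$ is continuous, and $\rho\varepsilon=\mathrm{id}$.

For $x\in K$, the inverse images of the neighbourhoods of $x$ are cofinal with the $D(f)$ such that $f(x)\ne0$. Their limit is the spectrum of the ring of germs at $x$. This ring is strictly henselian by the implicit function theorem.

Hence $R^q\rho_*\mathcal F=0$ for $q>0$, and $\rho_*\mathcal F\to\varepsilon^*\mathcal F$ is an isomorphism on stalks. The Leray spectral sequence concludes. □

**PROPOSITION 3.1.2.** *Let $J$ be a smooth affine variety and $K\to J(\mathbf C)$ a continuous map from a finite complex. This map lifts to a cofiltered system of smooth affine $J$-schemes which approximates $K$.*

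PROOF: The map makes $C(K)$ an $\mathcal O(J)$-algebra. Choose a surjection onto $C(K)$ from a polynomial $\mathcal O(J)$-algebra, and let $R$ be the henselization of the latter along the kernel. Then $R$ is a filtered colimit of smooth $\mathcal O(J)$-algebras $R_i$. The maps $R_i\to C(K)$ give compatible continuous maps $K\to U_i(\mathbf C)$, where $U_i=\mathrm{Spec}\,R_i$.

A finite local system $\mathcal A$ on $U_i(\mathbf C)$ is algebraic, and we have
$$\varinjlim_j H^*(U_j(\mathbf C),\mathcal A)=H^*_{\text{ét}}(\mathrm{Spec}\,R,\mathcal A)=H^*_{\text{ét}}(\mathrm{Spec}\,C(K),\mathcal A)=H^*(K,\mathcal A).$$
The first equality is Artin's comparison theorem together with passage to the limit. The second is Gabber's theorem [G94]: for a henselian pair $(R,I)$, a torsion sheaf has the same cohomology on $\mathrm{Spec}\,R$ and on $\mathrm{Spec}\,R/I$. The third is Lemma 3.1.1. By the definition of $\varepsilon$, the composite is the pullback to $K$. □

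### 3.2. Lifting

**LEMMA 3.2.1.** *Suppose that $(T_i)$ approximates $K$. Let $E\to T_0$ be a fibration with connected fibres having finitely many nonzero homotopy groups, all finite abelian. Let $f:K\to E$ lift $g_0$. Then for some $j$ the map $T_j\to T_0$ has a lift $s:T_j\to E$ with $sg_j\simeq f$.*

PROOF: We climb the Moore–Postnikov tower $E=E_m\to\cdots\to E_0=T_0$. Suppose that a lift $s_{q-1}:T_j\to E_{q-1}$ has been found. By homotopy lifting, we may assume that $s_{q-1}g_j$ equals the projection of $f$ to $E_{q-1}$.

Pull $E_q\to E_{q-1}$ back to $T_j$. We get a fibration whose fibres are Eilenberg–MacLane spaces, with $q$-th homotopy groups forming a finite local system $\mathcal A$. The map $f$ gives a section of its pullback to $K$.

The obstruction to a section over $T_j$ lies in $H^{q+1}(T_j,\mathcal A)$ and vanishes on $K$. By the injectivity in the definition of approximation, it vanishes after increasing $j$. Choose a section.

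Over $K$, this section differs from the given one by a class in $H^q(K,\mathcal A)$. By surjectivity, the class comes from $T_j$ after increasing $j$ again. Correcting the section by it gives $s_q$. □

### 3.3. Proof of Theorem 0.3

Let $F'\to X(\mathbf C)$ be the Moore–Postnikov truncation which retains the homotopy groups of the fibres up to degree $2d$. The map $F\to F'$ is $(2d+1)$-connected. So every map to $F'$ from a variety of complex dimension $d$ lifts to $F$. Also, two maps $K\to F$ which are homotopic in $F'$ are homotopic. We may thus assume $F=F'$.

Let $J\to X$ be a Jouanolou torsor, that is, an affine space bundle with affine total space. The map $K\to X(\mathbf C)$ lifts to $J(\mathbf C)$. By Proposition 3.1.2 and Lemma 3.2.1, there is a smooth affine variety $U$ over $X$ such that $f$ factors up to homotopy as
$$K\longrightarrow U(\mathbf C)\longrightarrow F,$$
the second map lifting $U\to X$. We keep only the component of $U$ which receives $K$.

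Choose a smooth projective compactification $\bar U$, with strict normal crossings boundary, to which $U\to X$ extends. Apply Lemma 3.2.1 again, now to the approximation of $U$ by root stacks. Up to homotopy, $U(\mathbf C)\to F$ extends to a lift $\bar U_N\to F$ of $\bar U_N\to X$.

By Proposition 1.3.1(ii), the map $K\to\bar U_N$ factors up to homotopy through a morphism $Y\to\bar U_N$, with $Y$ connected, smooth and projective of dimension $d$. We take for $s$ the composite $Y\to\bar U_N\to F$. □

PROOF of Corollary 0.5: Let $F$ be the homotopy fibre of the tautological map $X(\mathbf C)\to K(A^\vee,n)$. The fibres of $F\to X(\mathbf C)$ are $K(A^\vee,n-1)$. By the Serre spectral sequence, $H^i(X,\mathbf Z/\ell)\to H^i(F,\mathbf Z/\ell)$ is injective for $i<n$ and has kernel $A$ for $i=n$.

Choose a connected finite complex $K\to F$ carrying the mod $\ell$ homology of $F$ up to degree $n$, and apply Theorem 0.3. Then $s^*$ is injective in these degrees. □

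### 3.4. Retracts

**PROPOSITION 3.4.1.** *Let $K$ and $K'$ be simply connected finite complexes and $X$ a smooth projective variety. Suppose that some composite $K\xrightarrow{i}X(\mathbf C)\xrightarrow{\rho}K'$ is a rational equivalence. Then $K$ is a homotopy retract of a smooth projective variety.*

PROOF: The homotopy fibre of $\rho i$ is connected, with finite abelian homotopy groups. Let $F\to X(\mathbf C)$ be the homotopy pullback of $\rho i$ along $\rho$. The pair $(i,\mathrm{id})$ defines a map $K\to F$ whose composite with the projection $F\to K$ is the identity. By Theorem 0.3, this map factors through a smooth projective variety. □

We need one fact from rational homotopy theory. If $L$ is a formal simply connected finite complex, its rationalization $L_{\mathbf Q}$ is the mapping telescope of a sequence of rational equivalences $L\to L$ ([MOT71], [BMSS98]). Consequently:

(3.4.2) *every map from a finite complex to $L_{\mathbf Q}$ factors, up to homotopy, through a rational equivalence $L\to L_{\mathbf Q}$.*

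PROOF of Corollary 0.4: Suppose that $K'$ is a retract of $X$ and that $K$ has the rational homotopy type of $K'$. The variety $X$ is formal ([DGMS75], [Su77]), and a retract of a formal space is formal [FOT08]. By (3.4.2) there is a rational equivalence $K\to K'$. It factors through $X$, so Proposition 3.4.1 applies. This proves the first assertion.

Next we show that $K$ is a retract whenever it is rationally a wedge of spheres. Say there are $b$ spheres of dimension $2$, and further spheres of dimensions $n_1,\dots,n_r\ge3$.

Choose a smooth surface $S\subset\mathbf P^3$ of degree so large that $H^2(S,\mathbf Q)$ has an isotropic subspace $I$ of dimension $b$. Choose disjoint abelian varieties $Z_i\subset\{\mathrm{pt}\}\times\mathbf P^m$ of dimensions $n_i-2$, with $m$ large. Let $X$ be the blow-up of $S\times\mathbf P^m$ along their union. It is simply connected.

Let $h$ be the hyperplane class of $\mathbf P^m$. Choose a product of classes of degree one
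$$y_i\in H^{n_i-2}(Z_i,\mathbf Q),\qquad y_i\notin h\,H^{n_i-4}(Z_i,\mathbf Q).$$
This is possible because such products span the cohomology and $b_{n_i-4}(Z_i)<b_{n_i-2}(Z_i)$. Let $x_i=j_{i*}y_i\in H^{n_i}(X,\mathbf Q)$, where $j_i$ is the inclusion of the exceptional divisor over $Z_i$.

All products in $I\oplus\bigoplus\mathbf Qx_i$ vanish. Indeed, $I$ is isotropic and restricts to zero on the $Z_i$, the exceptional divisors are disjoint, and $y_i^2=0$.

Consider a product of two classes of positive degree, of total degree $n_i$. In the blow-up decomposition of $H^*(X,\mathbf Q)$, for $m$ large, its component in $j_{i*}H^*(Z_i,\mathbf Q)$ lies in $j_{i*}(hH^*(Z_i,\mathbf Q))$. So $I\oplus\bigoplus\mathbf Qx_i$ injects into the indecomposables of $H^*(X,\mathbf Q)$.

It follows that the ring $H^*(K,\mathbf Q)$ is a retract of $H^*(X,\mathbf Q)$. Both spaces being formal, there are maps $i_0:K\to X_{\mathbf Q}$ and $\rho_0:X_{\mathbf Q}\to K_{\mathbf Q}$ whose composite is a rational equivalence.

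By (3.4.2), write $i_0\simeq ei$ with $i:K\to X$ and $e:X\to X_{\mathbf Q}$. Then write $\rho_0e\simeq e'\rho$, with $\rho:X\to K$ and $e':K\to K_{\mathbf Q}$ a rational equivalence. Now $\rho i$ is a rational equivalence, and Proposition 3.4.1 applies.

This covers suspensions and complexes with finite reduced homology. A simply connected compact Lie group is rationally a product of spheres of dimension at least three, and a product of retracts is a retract. The first assertion then gives the last case. □

## 4. Comparison with earlier constructions

When $X$ is a point and $F=BG$ for a finite group $G$, the conclusion of Theorem 0.3 follows from Serre's construction [Se58], which Atiyah and Hirzebruch [AH62] used to disprove the integral Hodge conjecture. Ekedahl [E86] showed that smooth projective varieties can have nonzero Massey products mod $p$. Theorem 0.3 gives a general statement behind such examples: finite abelian homotopy groups and their Postnikov invariants can be prescribed in all degrees, up to a retract. Unlike Serre, we do not control the fundamental group of $Y$.

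Bhatt [Bh12] proved that cohomology with finite coefficients can be killed by proper covers. Corollary 0.5 prescribes exactly what is killed in a given degree, as Severi–Brauer varieties do for Brauer classes.

The idea behind Proposition 3.1.2 is that the varieties receiving a polyhedron compute its cohomology with finite coefficients. It appears in other forms in Ayoub's work on the motivic Hopf algebra [A14] and in Benoist's comparison theorem over Stein compacta [Be24].

Theorem 0.3 does not replace the argument of Section 2. The map $g$ is only continuous, so the retraction it induces in cohomology need not respect Hodge structures. Gerbes avoid this difficulty because they leave rational cohomology unchanged. We do not know whether every stable lattice in the realization of a rational Chow motive is the realization of an integral Chow motive.
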